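# Point vortex dynamics in viscous flow up to almost the diffusive time, for arbitrary configurations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the planar Navier–Stokes solution issued from $N$ point vortices with arbitrary positions and circulations, at high Reynolds number $\mathrm{Re}$. We prove that it stays close to a superposition of Lamb–Oseen vortices whose centres obey the Helmholtz–Kirchhoff law up to a small error. This holds over any polynomially long time, as long as the cores are smaller than their mutual distances by an arbitrarily small power of $\mathrm{Re}$. No symmetry, rigidity or stability of the motion is assumed. For vortices of one sign, the description holds unconditionally for $\mathrm{Re}^s$ turnover times, for every $s<1$. The proof replaces Arnold's energy by an adiabatic invariant, the total wave action of the perturbation.

## 1. Introduction

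Consider
$$\partial_t\omega+u\cdot\nabla\omega=\nu\Delta\omega,\qquad u=K*\omega,\qquad K(x)=\frac{x^\perp}{2\pi|x|^2},\qquad \omega(0)=\sum_{i=1}^N\Gamma_i\delta_{z_i^0},$$
with $N\ge2$ and $\Gamma_i\neq0$. We choose units so that $\sum|\Gamma_i|=1$ and $\min_{i\ne j}|z_i^0-z_j^0|=1$. Then $\mathrm{Re}=1/\nu$, the turnover time is $1$, and the diffusive time is $1/\nu$.

There is a unique global solution [7]. It splits as $\omega=\sum\Gamma_i\rho_i$, where the probability density $\rho_i$ solves $\partial_t\rho_i+u\cdot\nabla\rho_i=\nu\Delta\rho_i$ with $\rho_i(0)=\delta_{z_i^0}$. Set
$$z_i(t)=\int x\rho_i\,dx,\qquad z_{ij}=z_i-z_j,\qquad d(t)=\min_{i\ne j}|z_{ij}|,\qquad \ell=\sqrt{\nu t},$$
$$\hat\Omega_i(t,\xi)=\ell^2\rho_i(t,z_i+\ell\xi),\qquad G(\xi)=\frac{e^{-|\xi|^2/4}}{4\pi},\qquad V_i(z)=\sum_{j\ne i}\Gamma_jK(z_{ij}).$$
The physical picture is that $\hat\Omega_i\approx G$ and $\dot z\approx V(z)$ until two vortices come close enough to merge; see the introduction of [8].

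### Previous results

For general configurations, Gallay [8] proved this picture on fixed time intervals. The longest times known in general are of order $\log(1/\nu)$; see Ceci–Seis [3] and the discussion in [4].

Longer times have been reached only for rigid or self-similar motions.

- Times $\nu^{-s}$, for all $s<1$, were reached by Dolce–Gallay [5] for the dipole, by P. Zhang and Y. Zhang [14] for all other pairs, and by Dolce–Donati [4] for symmetric polygons.
- For self-similar triangles, Nguyen [13] treated the collapse, and Dolce–Tirotta [6] both the collapse and the expansion.

As [4] points out, the only known way past logarithmic times has been to exploit a special configuration. For the Euler equations, Meyer [11] confines general separated configurations of nearly circular vortices of size $\ell$ for times up to $\ell^{-1}|\log\ell|^{-1/2}$.

### New results

Define
$$a(t)=\sup_{t'\le t}\frac{\sqrt{\nu t'}}{d(t')},\qquad H(z)=\sum_{i\ne j}\Gamma_i\Gamma_j\log|z_{ij}|,\qquad I(z)=\sum_i\Gamma_i|z_i|^2 .$$

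**Theorem 1.** *Fix the circulations, $s\in(0,1)$ and $k\ge1$. There are $\nu_0,C>0$, independent of the initial positions, with the following property. Let $\nu\le\nu_0$ and $T\le\nu^{-k}$, and suppose that*
$$t\le\nu^{-s}d(t)^2\qquad\text{for }0\le t\le T. \tag{1.1}$$
*Equivalently, $a(T)^2\le\nu^{1-s}$. Then, for $0<t\le T$:*

**(a)** $\|\hat\Omega_i-G\|_{L^1}\le C(a^2+\nu^k)$.

**(b)** $|\dot z_i-V_i(z)|\le C(a^4+\nu^k)/d$.

**(c)** *$\sum\Gamma_iz_i$ is constant, $|H(z)-H(z^0)|\le C\nu^{(1-s)/2}$, and $|I(z)-I(z^0)|\le C\nu t\,(a^2+\nu^k)$.*

**(d)** *The expansion of Section 3 is valid to all orders. Truncated at a sufficiently high order, it gives profiles $\hat F_i$ and scaled velocities $U_i$ with $\|\hat\Omega_i-\hat F_i\|_{L^1}+|\ell\dot z_i-U_i|\le C\nu^k$.*

Hypothesis (1.1) only says that no two vortices are close to merging. By (c), it is often automatic.

**Corollary 2.** *Fix $s<1$ and an initial configuration of one of the following types:*

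1. *any number of vortices of the same sign, in any positions;*
2. *any two vortices;*
3. *any three vortices with $\sum_{i<j}\Gamma_i\Gamma_j|z^0_{ij}|^2\neq0$;*
4. *two positive vortices in the upper half-plane together with their negative mirror images (this includes leapfrogging);*
5. *a regular polygon of equal vortices, with or without a central vortex.*

*Then, for small $\nu$, $d(t)$ is bounded below on $[0,\nu^{-s}]$ uniformly in $\nu$. For $1\le t\le\nu^{-s}$,*
$$\Big\|\omega(t)-\sum_i\frac{\Gamma_i}{\nu t}\,G\Big(\frac{\cdot-z_i(t)}{\sqrt{\nu t}}\Big)\Big\|_{L^1}\le C\nu t,\qquad |\dot z-V(z)|\le C(\nu t)^2 .$$

The motion may be unstable or chaotic. One cannot compare $z(t)$ with a single point vortex trajectory over the whole interval, since even a rotating pair drifts out of phase at $t\sim\nu^{-2/3}$ [14]. By Gronwall's lemma, however, the centres in Corollary 2 follow an exact trajectory up to $o(1)$ on every window of length $c\log(1/\nu)$.

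We do not reach $s=1$. Nor do we recompute the explicit phase corrections of [4, 5, 14] or recover the superpolynomial time of [6].

### Idea of the proof

The linearized equation around an approximate solution contains terms of size $1/\nu$, which must cancel in the energy estimate. In [4, 5, 14] they cancel because the approximate solution is nearly steady in a moving frame, so that Arnold's energy is nearly conserved. For a general motion there is no such frame, and the cores exchange energy with the motion of the centres.

We use area-preserving coordinates in which every approximate vortex is radial. After translations are factored out, the linearized Euler flow is a slowly modulated Hamiltonian system. Its frequencies form a continuum with many resonances. But on the region that carries all but a negligible part of the vorticity, a gap separates the positive frequencies from the negative ones. The two groups can therefore be decoupled to all orders. The symplectic form then yields a positive conserved quantity, the wave action, and viscosity dissipates it.

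Such decoupling is classical in adiabatic theory [1, 12]. Our treatment of translations is a time-dependent version of the pseudo-momenta of [14].

## 2. Preliminaries

Constants depend only on the $\Gamma_i$, $s$ and $k$, and $\nu$ is small. We write $\xi=(r\cos\theta,r\sin\theta)$ and $\{f,h\}=\nabla^\perp f\cdot\nabla h$. The operator $\Delta^{-1}$ is convolution with $\frac1{2\pi}\log|\xi|$, and $P_0$ is the angular average. We call $f$ *non-radial* if $P_0f=0$. Put
$$\mathcal L=\Delta+\tfrac12\xi\cdot\nabla+1,\qquad \mathcal L^*=G^{-1}\mathcal LG=\Delta-\tfrac12\xi\cdot\nabla,\qquad g_0=\tfrac12G,\qquad \varpi=\frac{1-e^{-r^2/4}}{2\pi r^2}.$$
Then $\{f,G\}=g_0\partial_\theta f$ and $\{\Delta^{-1}G,f\}=\varpi\,\partial_\theta f$. The profiles solve
$$\ell^2\partial_t\hat\Omega_i+\ell\big(u(z_i+\ell\xi)-\dot z_i\big)\cdot\nabla\hat\Omega_i=\nu\mathcal L\hat\Omega_i. \tag{2.1}$$

### 2.1. A priori bounds

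**Lemma 3.** *Uniformly in $\nu$ and $t$,*
$$\|\hat\Omega_i\|_\infty+\ell\|u\|_\infty+\nu\|\nabla\hat\Omega_i\|_\infty\le C,\qquad \int r^n\hat\Omega_i\le C_n\nu^{-n}. \tag{2.2}$$
*For fixed $\nu$ we have $\hat\Omega_i\le C_\nu e^{-2r^2/9}$. Moreover, as $t\to0$, $\|\hat\Omega_i-G\|_1=O_\nu(t^{1/4})$ and $\hat\Omega_i\to G$ uniformly.*

*Proof.* We use two known facts [2, 7]. First, $\|\rho_i\|_\infty\le C/(\nu t)$ with $C$ universal. Second, for each $b<1$,
$$\rho_i\le C_{\nu,b}\,t^{-1}e^{-b|x-z_i^0|^2/(4\nu t)}.$$
The inequality
$$\big\||K|*|f|\big\|_\infty\le C\|f\|_1^{1/2}\|f\|_\infty^{1/2} \tag{2.3}$$
gives $\|u\|_\infty\le C/\ell$. Thus the drift displaces particles, and $z_i$, by at most $C\ell/\nu$. This gives the moment bound and the Gaussian bound. The gradient bound is the interior parabolic estimate on cylinders of radius $\nu\ell$ and duration $\nu^2t$, where the rescaled drift is bounded.

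As in [10], let $\mathrm{Ent}=\int\hat\Omega_i\log(\hat\Omega_i/G)$, which is bounded for fixed $\nu$. By (2.1) and the logarithmic Sobolev inequality,
$$t\,\mathrm{Ent}'\le-\mathrm{Ent}+\frac{\ell}{2\nu}\int\xi\cdot u(z_i+\ell\xi)\,\hat\Omega_i\,d\xi.$$
The self-induced velocity contributes zero, by antisymmetry. For small $t$ the other vortices contribute $O_\nu(t^{1/2})$, by the Gaussian bound. Hence $\mathrm{Ent}=O_\nu(t^{1/2})$, and Pinsker's inequality gives the $L^1$ rate. Uniform convergence follows from the gradient bound. ∎

### 2.2. The small parameter

Set
$$\kappa=\frac{1-s}4,\qquad\gamma=\frac{\kappa}{k+3},\qquad \varepsilon(t)=\nu^\kappa(\nu^kt)^\gamma,\qquad L=\log\frac1\varepsilon .$$
By (1.1), $\ell/d\le\nu^{2\kappa}$. Since $|d-1|\le C\ell/\nu$ and $d\ge\ell$, we also have $d\ge c\nu$. Hence $\ell/d\le C\nu^{-(k+1)/2}(\nu^kt)^{1/2}$. Interpolating these two bounds with exponents $1-2\gamma$ and $2\gamma$ gives
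$$a(t)<\varepsilon(t)\le\nu^\kappa\qquad(0<t\le T).$$

We write $A\lessapprox B$ if $A\le C_\delta\varepsilon^{-\delta}B$ for every $\delta>0$. Thus $L^n\lessapprox1$. A quantity is *negligible* if it is $O(\varepsilon^n)$ for every $n$; an example is $e^{-cL^2}$. Each of $\nu$, $\ell$ and $\ell/d$ is bounded below by a fixed power of $\varepsilon$, so dividing by them preserves negligibility.

Fix a smooth $\zeta:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put $\zeta_n=\zeta(r/nL)$.

### 2.3. The linearization at the Gaussian

Let $\mathcal P$ be the Fréchet algebra of smooth functions $f$ with $\sup e^{-\delta r}|\partial^\alpha f|<\infty$ for all $\alpha$ and all $\delta>0$. For $f$ in a bounded subset of $\mathcal P$, every derivative is $\lessapprox1$ on $\{r\le CL\}$. Define
$$\mathcal M\varphi=\varpi\varphi+\Delta^{-1}(g_0\varphi).$$
Since $g_0\xi=-\nabla G$, the operator $\mathcal M$ annihilates linear functions. The next lemma is essentially known [8, 9].

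**Lemma 4.** (i) *For non-radial $f\in L^2$,*
$$\big\langle(\varpi+\sqrt{g_0}\,\Delta^{-1}\sqrt{g_0})f,f\big\rangle+\Big|\int\sqrt{g_0}\,\xi f\Big|^2\ge c\int\varpi |f|^2 .$$
(ii) *Every non-radial $\psi\in\mathcal P$ can be written as $\mathcal M\varphi+v\cdot\xi^\perp$, where the non-radial function $\varphi\in\mathcal P$ and the vector $v\in\mathbb R^2$ depend linearly and continuously on $\psi$.*

*Proof.* Let $b=(g_0/\varpi)^{1/2}$. The operator $\mathcal K=-b\Delta^{-1}b$ is compact and self-adjoint on $L^2$. On the angular mode $m\ne0$ it has the positive kernel
$$\frac{b(r)b(r')}{2|m|}\Big(\frac{\min(r,r')}{\max(r,r')}\Big)^{|m|}.$$
For $|m|=1$ it has the positive eigenfunction $r\sqrt{g_0\varpi}$, with eigenvalue $1$. By the Perron–Frobenius theorem, this eigenvalue is simple and is the largest. For $|m|\ge2$ the kernel is at most half of the kernel for $|m|=1$, so the norm is at most $1/2$.

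Thus $1-\mathcal K\ge0$ on non-radial functions, with null space spanned by the functions $\sqrt{g_0\varpi}\,\xi_j$. In terms of $\sqrt\varpi f$, the form in (i) is a compact perturbation of the identity. It is nonnegative and has trivial null space. This proves (i).

For (ii), choose $v$ so that $\psi'=\psi-v\cdot\xi^\perp$ satisfies $\int g_0\xi\psi'=0$. The equation $\mathcal M\varphi=\psi'$ reads $(1-\mathcal K)(\sqrt{g_0\varpi}\,\varphi)=b\psi'$, and the Fredholm alternative solves it. The function $\phi=\Delta^{-1}(g_0\varphi)$ is bounded and satisfies $\Delta\phi=b^2(\psi'-\phi)$. So all its derivatives are bounded, and $\varphi=(\psi'-\phi)/\varpi\in\mathcal P$. Each step is continuous. ∎

### 2.4. Area-preserving charts

Given compactly supported functions $\chi_i(\xi)$, let $\Phi_i^\varsigma$ be the flow of $\nabla^\perp\chi_i$. Put
$$\Phi_i=\Phi_i^1,\qquad X_i=z_i+\ell\Phi_i,\qquad E_if=\int_0^1f\circ\Phi_i^\varsigma\,d\varsigma,\qquad \mathcal L_if=\big(\mathcal L(f\circ\Phi_i^{-1})\big)\circ\Phi_i .$$
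If $\chi_i$ depends on a parameter and $f$ does not, Duhamel's formula gives
$$\partial(f\circ\Phi_i)=\{E_i\partial\chi_i,\,f\circ\Phi_i\}. \tag{2.4}$$
Composition with $\Phi_i$ preserves brackets. So by (2.1), $\Omega_i=\hat\Omega_i\circ\Phi_i$ solves
$$\ell^2\partial_t\Omega_i+\{\Psi_i,\Omega_i\}=\nu\mathcal L_i\Omega_i,\qquad \Psi_i=\sum_j\Gamma_jS_{ij}\Omega_j-\ell\dot z_i\cdot\Phi_i^\perp-E_i(\ell^2\dot\chi_i). \tag{2.5}$$
Here we identify $\mathbb R^2$ with $\mathbb C$ and set $y_{ij}=\ell/z_{ij}$. The operators $S_{ii}$ and $S_{ij}$, $j\ne i$, have the respective kernels
$$\frac1{2\pi}\log|\Phi_i(\xi)-\Phi_i(\xi')|,\qquad \frac1{2\pi}\log\big|1+y_{ij}\big(\Phi_i(\xi)-\Phi_j(\xi')\big)\big| .$$
Each kernel differs from $\frac1{2\pi}\log|X_i(\xi)-X_j(\xi')|$ by a constant, and $S_{ij}^*=S_{ji}$.

## 3. The approximate solution

We look for charts in which (2.5) has a *radial* approximate solution $F_i$. The radial corrections depend on the history of the motion, as observed in [8]. We therefore treat them at first as independent variables.

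### 3.1. Formal series

Give weight $1$ to $\nu$ and to the real and imaginary parts of the $y_{ij}$. For $n\ge2$, give weight $n$ to a variable $p_n=(p_{n,i})_i$, where each $p_{n,i}\in\mathcal P$ is radial and $\int Gp_{n,i}=0$.

A *term* is a monomial in $(\nu,y)$ times a continuous multilinear function of finitely many of the $p_n$, with values in $\mathcal P$ or in a finite-dimensional space. A *series* has finitely many terms of each weight. A series is *small* if each of its terms is at least quadratic in $y$ or contains some $p_n$.

Set $F_i=G(1+\sum_np_{n,i})$ and $g_i=-r^{-1}\partial_rF_i$, so that $\{f,F_i\}=g_i\partial_\theta f$. The series $g_i/g_0$ starts with $1$ and is therefore invertible. We seek series
$$\chi=\sum_{n\ge2}\chi_n,\qquad\sigma=\sum_{n\ge2}\sigma_n,\qquad U=\sum_{n\ge1}U_n,$$
indexed by weight, each with $N$ components. The leading term of $U$ is $\ell V$, which is linear in $y$.

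Define derivations, both vanishing on $\nu$, by
$$\mathcal D_0y_{ij}=-y_{ij}^2(U_i-U_j),\qquad\mathcal D_0p_n=0,\qquad \mathcal D_1y_{ij}=\tfrac12y_{ij},\qquad\mathcal D_1p_n=\mathcal L^*p_n+\sigma_n .$$
Then $\mathcal D=\mathcal D_0+\nu\mathcal D_1$ represents $\ell^2\,d/dt$, and it raises weights. Compositions with $\Phi_i^\varsigma$ are expanded as $\exp(\varsigma\{\chi_i,\cdot\})$. The kernel of $S_{ij}$, $j\ne i$, is expanded in powers of $y_{ij}$, and $S_{ii}F_i=(\Delta^{-1}(F_i\circ\Phi_i^{-1}))\circ\Phi_i$.

**Lemma 5.** *There are such series, with $\chi$, $\sigma$ and $U-\ell V$ small, for which*
$$\mathcal DF_i+\{\Psi_i^a,F_i\}=\nu\mathcal L_iF_i,\qquad \int\Phi_iF_i=0, \tag{3.1}$$
*where $\Psi^a_i=\sum_j\Gamma_jS_{ij}F_j-U_i\cdot\Phi_i^\perp-E_i\mathcal D\chi_i$. Their terms of weight $n$ involve only the $p_m$ with $m<n$. Moreover,*
$$U_i=\sum_{j\ne i}\Gamma_j\iint\ell K\big(X_i(\xi)-X_j(\xi')\big)F_i(\xi)F_j(\xi')\,d\xi\,d\xi'. \tag{3.2}$$

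*Proof.* The radial and non-radial parts of the first equation in (3.1) are
$$\sigma_i=G^{-1}P_0(\mathcal L_i-\mathcal L)F_i,\qquad \partial_\theta\Psi_i^a=\nu g_i^{-1}(1-P_0)(\mathcal L_i-\mathcal L)F_i. \tag{3.3}$$
Modulo small series, $\chi=\sigma=0$ and $U=\ell V$ solve these equations. Indeed, the part of $\sum_{j\neq i}\Gamma_jS_{ij}G$ that is linear in $y$ equals $\ell V_i\cdot\xi^\perp$.

Let $n\ge2$, and suppose that all terms of weight less than $n$ have been found. At weight $n$, the contribution of $\chi_n$ to the first equation in (3.3) is $-G^{-1}P_0\mathcal L\{\chi_{n,i},G\}=0$. So this equation defines $\sigma_n$ from known terms. We have $\int G\sigma_{n,i}=0$, since $\int\mathcal L_if=\int\mathcal Lf=0$.

The part of $S_{ii}G$ that is linear in $\chi_i$ is
$$\{\chi_i,\Delta^{-1}G\}-\Delta^{-1}\{\chi_i,G\}=-\mathcal M\partial_\theta\chi_i.$$
At weight $n$, the variable $p_n$ contributes only a radial function to $\Psi_i^a$. The second equation in (3.3) therefore reads
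$$\partial_\theta\big(\Gamma_i\mathcal M\partial_\theta\chi_{n,i}+U_{n,i}\cdot\xi^\perp\big)=\text{a known, small, non-radial expression}.$$
The operator $\partial_\theta$ is continuously invertible on the non-radial elements of $\mathcal P$, so Lemma 4(ii) solves this equation.

We may still add a linear function to $\chi_{n,i}$. We use this freedom to satisfy the second equation in (3.1), which at weight $n$ prescribes $\int G\,\nabla^\perp\chi_{n,i}$. This completes the induction.

Finally, $F_i\circ\Phi_i^{-1}$ has mass $1$ and first moment $0$. It solves the formal version of (2.1), with $U_i$ in place of $\ell\dot z_i$. The first moment of that equation is (3.2). ∎

### 3.2. Truncation

Fix $q=2k+5$ and a large integer $M$. Using the *true* centres $z(t')$ in $\sigma_n$, define successively for $n\le M$
$$p_n(t)=\int_0^te^{\log(t/t')\mathcal L^*}\sigma_n(t')\,\frac{dt'}{t'},$$
so that $t\dot p_n=\mathcal L^*p_n+\sigma_n$. Mehler's formula
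$$e^{\tau\mathcal L^*}f(\xi)=\int f\big(e^{-\tau/2}\xi+\sqrt{1-e^{-\tau}}\,\xi'\big)G(\xi')\,d\xi'$$
shows that $e^{\tau\mathcal L^*}f=O(e^{-\tau/2})$ in $\mathcal P$ when $\int Gf=0$. By induction,
$$p_n,\ t\dot p_n=O\big(a^2(a+\nu)^{n-2}\big)\quad\text{in }\mathcal P. \tag{3.4}$$

From now on the $p_n(t)$ are fixed functions of time, and $(z,t)$ is a free parameter subject to $|y_{ij}|<\varepsilon(t)$. Redefine
$$\chi_i=\zeta_7\sum_{n\le M}\chi_{n,i},\qquad F_i=G\Big(1+\zeta_7\sum_{n\le M}p_{n,i}\Big),\qquad U=\sum_{n\le M}U_n .$$
Let $\Phi_i,X_i,E_i,\mathcal L_i,S_{ij},g_i$ be the corresponding exact objects, and put $\hat F_i=F_i\circ\Phi_i^{-1}$. Note that $F_i$ and $g_i$ do not depend on the parameter $z$.

For $c\in\mathbb R^{2N}$ write $\partial_c=\ell\,c\cdot\nabla_z$. Put $\mathcal D_0=\partial_U$, and let $\partial_\tau$ be $t\partial_t$ at fixed $z$. Along the true path,
$$\ell^2\frac d{dt}=\mathcal D_0+\partial_\beta+\nu\partial_\tau,\qquad \beta:=\ell\dot z-U. \tag{3.5}$$

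A *parameter derivative* is a product of any number of the derivatives $\ell\partial_z$ and at most one $\partial_\tau$. We write $f=\mathcal O(b)$ if $f$ and all its mixed $\xi$-derivatives and parameter derivatives are $\lessapprox b$ on $\{r\le6L\}$. Then $U=\mathcal O(\varepsilon)$, and
$$\chi_i,\quad\Phi_i-\mathrm{id},\quad F_i/G-1,\quad g_i/g_0-1\ =\ \mathcal O(\varepsilon^2). \tag{3.6}$$
The bounds (3.6) in fact hold on the whole plane. In particular $g_i>0$. Define
$$h_i[c]=c_i\cdot\Phi_i^\perp+E_i\partial_c\chi_i,\qquad \Psi_i^0=\sum_j\Gamma_jS_{ij}F_j-h_i[U].$$

**Lemma 6.** *If $M$ is large enough, then*
$$\Psi_i^0-\Gamma_i\Delta^{-1}G=\mathcal O(\varepsilon),\qquad(1-P_0)\Psi_i^0=\mathcal O(\nu\varepsilon). \tag{3.7}$$
*At $z=z(t)$, the residual*
$$R_i=\nu\partial_\tau F_i+\{\Psi_i^0-\nu E_i\partial_\tau\chi_i,F_i\}-\nu\mathcal L_iF_i$$
*satisfies $|R_i|\lessapprox\varepsilon^2\nu^{q+1}G$ on $\{r\le6L\}$. The identities $\int F_i=1$, $\int\Phi_iF_i=0$ and (3.2) hold up to errors $\lessapprox\varepsilon^2\nu^q$.*

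*Proof.* Apply Taylor's formula with integral remainder, in $\varsigma$ to each composition $f\circ\Phi_i^\varsigma$, and in $y_{ij}$ to the kernels with $j\ne i$ on $\{r,r'\le20L\}$. These formulas may be differentiated in $\xi$ and in the parameters. By (3.6), $G\circ\Phi_i^\varsigma$ is comparable to $G$.

The cutoff $\zeta_7$ and the region $r'\ge20L$ affect the quantities in the statement only through Gaussian tails over $\{r'\ge6L\}$, which are negligible. Hence each quantity equals its formal series, truncated at weight $M$, up to an error $\lessapprox\varepsilon^2(\varepsilon+\nu)^{M-1}$. For $R_i$ the error carries a factor $G$. For $\Psi^0_i$ the bound holds in the sense of $\mathcal O$. Choose $M$ so that $(\varepsilon+\nu)^{M-1}\le\nu^{q+1}$.

Formally $\Psi_i^0=\Psi_i^a+\nu E_i\mathcal D_1\chi_i$. So by (3.3), $\partial_\theta\Psi_i^0$ is $\nu$ times a small series. This is an identity in the free variables, so it gives (3.7) for all $(z,t)$.

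On the true path, $\partial_\tau$ acts on $y$ and on the $p_n$ exactly as $\mathcal D_1$ does. The remaining claims therefore follow from (3.1) and (3.2). ∎

The next identity expresses that moving the centres produces an approximate solution of the linearized Euler equations. Put
$$\varpi_i=(\Gamma_ir)^{-1}\partial_rP_0\Psi_i^0=\varpi+\mathcal O(\varepsilon).$$

**Lemma 7.** *For each fixed $c\in\mathbb R^{2N}$,*
$$\mathcal D_0h_i[c]+\Gamma_i\varpi_i\partial_\theta h_i[c]+\sum_jS_{ij}\big(\Gamma_jg_j\partial_\theta h_j[c]\big)=-h_i[\partial_cU]+(\text{a radial function})+\mathcal O(\nu\varepsilon).$$

*Proof.* By (2.4), $\partial_c(\varphi\circ X_i)=\{h_i[c],\varphi\circ X_i\}$ for every function $\varphi$. We compute modulo functions independent of $\xi$. Since $\partial_c$ and $\partial_{c'}$ commute, the Jacobi identity gives
$$\partial_ch_i[c']=\partial_{c'}h_i[c]+\{h_i[c],h_i[c']\}.$$
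Differentiating the kernel $\log|X_i(\xi)-X_j(\xi')|$ and integrating by parts in $\xi'$ gives
$$\partial_c(S_{ij}F_j)=\{h_i[c],S_{ij}F_j\}-S_{ij}\{h_j[c],F_j\}.$$
Together these yield
$$\partial_c\Psi_i^0=\{h_i[c],\Psi_i^0\}-\sum_jS_{ij}\big(\Gamma_jg_j\partial_\theta h_j[c]\big)-\mathcal D_0h_i[c]-h_i[\partial_cU].$$
By (3.7), up to $\mathcal O(\nu\varepsilon)$, the left side is radial and the bracket equals $-\Gamma_i\varpi_i\partial_\theta h_i[c]$. ∎

## 4. The adiabatic invariant

### 4.1. Operators

We work on $L^2(\mathbb R^2;\mathbb C^N)$. Let $J=\mathrm{diag}(\Gamma_i\partial_\theta)$. For $\mu=(i,m)$, let $P_\mu$ be the projection on the angular mode $m$ of component $i$. On its range $J=\mathrm i\lambda_\mu$, where $\lambda_\mu=\Gamma_im$. Let $P_+$, $P_-$ and $P_0$ be the projections on $\lambda>0$, $\lambda<0$ and $\lambda=0$. The last is the angular average, as before.

The *diagonal part* of an operator $Y$ is $P_+YP_++P_-YP_-+P_0YP_0$. The rest is its *off-diagonal part*. The unperturbed wave action is the quadratic form of
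$$Q_0=P_0+|J|^{-1}(1-P_0).$$

For a family of operators $Y(z,t)$ and a size $b$, we use two classes.

- $Y\in b\mathcal A$ if all iterated commutators of $Y$ with $J$, including $Y$ itself, have norm $\lessapprox b$ on $H^1$ and on $H^{-1}$.
- $Y\in b\mathcal I$ if the same bounds hold for all the products $J^nYJ^{n'}$, $n,n'\ge0$.

In both cases we require the same of all parameter derivatives of $Y$. The bounds then also hold on $L^2$, by interpolation.

The class $\mathcal A$ is an algebra closed under adjoints. The class $\mathcal I$ is an ideal in it, stable under multiplication by $J$. The derivation $\mathcal D_0$ maps $b\mathcal I$ to $\varepsilon b\mathcal I$.

If $Y\in b\mathcal A$, then $\|P_\mu YP_{\mu'}\|\lessapprox b\,|\lambda_\mu-\lambda_{\mu'}|^{-n}$ for all $n$. On off-diagonal blocks, $|\lambda_\mu-\lambda_{\mu'}|=|\lambda_\mu|+|\lambda_{\mu'}|$. Summing over blocks, we obtain:
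$$\text{the off-diagonal part of an element of } b\mathcal A\text{ or of }bJ\mathcal A\text{ lies in }b\mathcal I. \tag{4.1}$$

The linearized Euler operator will be $JA$, where $A=A_0+B$ is real and symmetric:
$$A_0=\varpi+1-\zeta_2+\sqrt{g_0}\,\Delta^{-1}\sqrt{g_0},$$
$$B_{ij}=\zeta_2\Big[\sqrt{g_i}\,S_{ij}\sqrt{g_j}+\delta_{ij}\big(\varpi_i-\varpi-\sqrt{g_0}\,\Delta^{-1}\sqrt{g_0}\big)\Big]\zeta_2 .$$
The term $1-\zeta_2$ vanishes on $\{r\le2L\}$, where the perturbation will be supported. Its purpose is to create a spectral gap.

We claim that $B\in\varepsilon\mathcal A$. The multiplication operator and the kernels with $i\ne j$ are smooth and of size $\varepsilon$. The kernel with $i=j$ has the form
$$b_1(\xi,\xi')\log|\xi-\xi'|+b_2\Big(\xi,\xi',\frac{\xi-\xi'}{|\xi-\xi'|}\Big),$$
where $b_1,b_2$ are smooth, supported in $\{r,r'\le4L\}$, and have all derivatives $\lessapprox\varepsilon$. To see this, write $\Phi_i(\xi)-\Phi_i(\xi')$ as an average of $D\Phi_i$ applied to $\xi-\xi'$.

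This form is preserved by parameter derivatives. It is also preserved by commutation with $\partial_\theta$, which acts on kernels as $\partial_\theta+\partial_{\theta'}$. The gradient of such a kernel is $\lessapprox\varepsilon/|\xi-\xi'|$. By Schur's test, the operator and its adjoint map $L^2$ to $H^1$ with norm $\lessapprox\varepsilon$. This proves the claim.

Define the *pseudo-momenta* $\Xi,\Xi_0:\mathbb R^{2N}\to L^2$ by
$$\Xi c=\big(\sqrt{g_i}\,h_i[c]\big)_i,\qquad \Xi_0c=\big(\sqrt{g_0}\,c_i\cdot\xi^\perp\big)_i .$$
Let $\Pi_0$ be the orthogonal projection onto $(\operatorname{ran}\Xi_0)^\perp$.

**Proposition 8.** *There are real operators $W\in\Pi_0+\varepsilon\mathcal I$ and $D\in J\mathcal A+\mathcal I$ such that*
$$WJ\Xi=0,\qquad Q_0D+D^*Q_0=0,\qquad WJA-(\mathcal D_0W)-DW\in\nu\varepsilon\,\mathcal I .$$

Thus $\langle Q_0Wf,Wf\rangle$ does not see displacements of the centres. It is conserved by the linearized Euler flow up to an error smaller than the viscous term.

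### 4.2. Proof of Proposition 8

*Step 1: removing the translations.* Say that a map $\mathbb R^{2N}\to L^2$ has size $b$ if its columns are $\lessapprox b$ in $H^1$ after applying any power of $J$ and any parameter derivative. Then $\Xi-\Xi_0$ has size $\varepsilon$.

Multiply the identity of Lemma 7 by $\sqrt{g_i}$. The cutoffs in $A$ and the region $r\ge L$ contribute negligibly. With $\mathsf mc=-\partial_cU$, we obtain
$$(\mathcal D_0\Xi)+AJ\Xi=\Xi\,\mathsf m+\mathsf r+(\text{size }\nu\varepsilon),\qquad \mathsf r:=P_0\big((\mathcal D_0\Xi)+AJ\Xi-\Xi\mathsf m\big).$$
Here $J\mathsf r=0$. Also $\mathsf r$ has size $\varepsilon$, because $P_0A_0J=0$.

Since $J$ maps $\operatorname{ran}\Xi_0$ bijectively to itself, the matrix $\Sigma=\Xi^*J\Xi$ has a bounded inverse. Set
$$\Pi=1-J\Xi\,\Sigma^{-1}\Xi^*\in\Pi_0+\varepsilon\mathcal I,\qquad\text{so that}\qquad\Pi J\Xi=0,\quad\Xi^*\Pi=0 .$$
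Let $\mathcal N=\mathcal D_0+JA$, acting on functions that depend on $z$. Write $\equiv$ for equality up to terms of size $\nu\varepsilon$ or in $\nu\varepsilon\mathcal I$. The identity above and its adjoint give
$$\mathcal N\circ J\Xi\equiv J\Xi\circ(\mathcal D_0+\mathsf m),\qquad \Xi^*\circ\mathcal N\equiv(\mathcal D_0-\mathsf m^*)\circ\Xi^*-\mathsf r^*.$$
Hence $\Pi\mathcal N(1-\Pi)\equiv0$ and $(1-\Pi)\mathcal N\Pi\equiv-J\Xi\Sigma^{-1}\mathsf r^*\Pi$. Using also $\Xi^*\Pi=0$, we get
$$\Pi\circ\mathcal N\equiv(\mathcal D_0+\mathbb L)\circ\Pi,\qquad \mathbb L=J\big(A+\Xi\Xi^*+\Xi\Sigma^{-1}\mathsf r^*\big). \tag{4.2}$$
Moreover $\mathbb L-\mathbb L_0\in\varepsilon J\mathcal A$, where $\mathbb L_0=JA_1$ and $A_1=A_0+\Xi_0\Xi_0^*$.

*Step 2: the algebraic structure.* Let $\mathfrak g$ be the set of real operators $Y\in J\mathcal A+\mathcal I$ such that
$$P_0Y=0,\qquad YJ+JY^*=0.$$
It contains $\mathbb L_0$ and $\mathbb L$, because $A$ is symmetric and $J\mathsf r=0$. It is stable under $\mathcal D_0$ and under taking diagonal parts. For $\Theta\in\mathfrak g\cap\mathcal I$, it is stable under commutation with $\Theta$ and under conjugation by $e^\Theta$.

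Suppose $D\in\mathfrak g$ is diagonal. Then $DP_0=P_0D=0$. Since $|J|=-\mathrm i(P_+-P_-)J$, we also have $D|J|+|J|D^*=0$. Therefore
$$Q_0D+D^*Q_0=0\qquad\text{for every diagonal }D\in\mathfrak g. \tag{4.3}$$

*Step 3: the homological equation.* We show that for every off-diagonal $O\in\mathfrak g\cap b\mathcal I$ there is $\Theta\in\mathfrak g\cap b\mathcal I$ with $[\Theta,\mathbb L_0]=-O$.

The operator $A_1$ commutes with every $P_\mu$ and does not depend on $z$. By Lemma 4(i), on non-radial functions,
$$A_1\ge c\varpi+1-\zeta_2\ge cL^{-2}.$$
It is the sum of multiplication by $\varpi+1-\zeta_2$, which is at least $cL^{-2}$ and has bounded gradient, and a bounded operator from $L^2$ to $H^1$. Duhamel's formula and duality therefore give, for $\varsigma\ge0$,
$$\big\|\partial_\tau^j\,e^{-\varsigma A_1}(1-P_0)\big\|_{H^{\pm1}\to H^{\pm1}}\le C(1+\varsigma)^5e^{-c\varsigma/L^2},\qquad j=0,1.$$

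On an off-diagonal block $(\mu,\mu')$, the equation for $\Theta$ is
$$|\lambda_\mu|A_1\Theta_{\mu\mu'}+|\lambda_{\mu'}|\Theta_{\mu\mu'}A_1=-\mathrm i\,\mathrm{sgn}(\lambda_\mu-\lambda_{\mu'})\,O_{\mu\mu'}.$$
At least one of $\lambda_\mu,\lambda_{\mu'}$ is nonzero. So there is a unique bounded solution, namely
$$\Theta_{\mu\mu'}=-\mathrm i\,\mathrm{sgn}(\lambda_\mu-\lambda_{\mu'})\int_0^\infty e^{-\varsigma|\lambda_\mu|A_1}\,O_{\mu\mu'}\,e^{-\varsigma|\lambda_{\mu'}|A_1}\,d\varsigma .$$
We set the diagonal part of $\Theta$ to zero. The integral costs only a power of $L$, uniformly in the block, so $\Theta\in b\mathcal I$.

Finally, $\mathbb L_0$ is real, skew-adjoint, and commutes with $J$ and $P_0$. Hence $\Theta-\bar\Theta$, $P_0\Theta$ and $\Theta J+J\Theta^*$ are off-diagonal solutions of the homogeneous equation. They vanish by uniqueness, so $\Theta\in\mathfrak g$.

*Step 4: iteration.* We construct real operators $\mathcal U_n\in1+\varepsilon\mathcal I$ such that
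$$\mathcal U_n\circ(\mathcal D_0+\mathbb L)=(\mathcal D_0+\mathbb L_0+Y_n)\circ\mathcal U_n,$$
where $Y_n\in\mathfrak g\cap\varepsilon(J\mathcal A+\mathcal I)$ has off-diagonal part $O_n\in\varepsilon^n\mathcal I$. By (4.1), $\mathcal U_1=1$ works.

Given $\mathcal U_n$, use Step 3 to solve $[\Theta,\mathbb L_0]=-O_n$, and set $\mathcal U_{n+1}=e^\Theta\mathcal U_n$. Then
$$Y_{n+1}=Y_n+\int_0^1e^{\varsigma\Theta}\big(-O_n+[\Theta,Y_n]-(\mathcal D_0\Theta)\big)e^{-\varsigma\Theta}\,d\varsigma .$$
This operator belongs to $\mathfrak g$. It differs from the diagonal operator $Y_n-O_n$ by an element of $\varepsilon^{n+1}\mathcal I$, which completes the induction.

Stop at a fixed $n\ge1+1/\kappa$, so that $\varepsilon^n\le\nu\varepsilon$. Take $W=\mathcal U_n\Pi$ and $D=\mathbb L_0+Y_n-O_n$. The proposition follows from (4.2) and (4.3). ∎

## 5. The nonlinear estimate

From now on everything is evaluated at $z=z(t)$. Let $w_i=\Omega_i-F_i$. By Lemma 3 and (3.6), for fixed $\nu$ we have $\|w\|_1=o(\varepsilon^{1/4})$ as $t\to0$. So there is a maximal $T'\in(0,T]$ such that
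$$\|w\|_1\le\nu^2\varepsilon^{1/4}\qquad\text{on }(0,T']. \tag{5.1}$$
We work on this interval and improve (5.1).

The true scaled velocity $\ell\dot z_i$ is given by the right side of (3.2) with $\Omega$ in place of $F$. Put $\phi_i=\sum_j\Gamma_jS_{ij}w_j$. Then (2.3), Lemma 6 and (5.1) give
$$|\beta|\le C\nu^2\varepsilon^{1/4},\qquad\|\nabla\phi_i\|_\infty\le C\nu\varepsilon^{1/8}.$$
By (3.5), the stream function in (2.5) is $\Psi_i=\Psi_i^0+\phi_i-h_i[\beta]-\nu E_i\partial_\tau\chi_i$. With (3.7), this gives
$$\Psi_i=P_0\Psi_i^0+\Psi_i',\qquad|\nabla\Psi_i'|\le C\nu\varepsilon^{1/8}\quad\text{on }\{r\le6L\}. \tag{5.2}$$

### 5.1. The tails

**Lemma 9.** *On $(0,T']$ we have $\Omega_i\le C(e^{-r^2/5}+e^{-L^2})$.*

*Proof.* Let $\mathcal T=t\partial_t+\nu^{-1}\{\Psi_i,\cdot\}-\mathcal L_i$, so that $\mathcal T\Omega_i=0$. Consider the radial function
$$\mathcal B=\zeta_3e^{-r^2/5}+e^{-L^2}.$$
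Since $t\dot L=-\gamma$, we have $\mathcal Te^{-L^2}=(2\gamma L-1)e^{-L^2}\ge e^{-L^2}$.

The radial part of $\Psi_i$ does not act on $\mathcal B$. By (3.6) and (5.2), on $\{3\le r\le3L\}$,
$$\mathcal Te^{-r^2/5}=\Big(\frac{r^2}{25}-\frac15+O(\varepsilon^{1/9})\Big)e^{-r^2/5}\ge0 .$$
On $\{3L\le r\le6L\}$ we have $|\mathcal T(\zeta_3e^{-r^2/5})|\le CL^2e^{-9L^2/5}\le e^{-L^2}$. Hence $\mathcal T\mathcal B\ge0$ on $\{r\ge3\}$.

By (2.2), there is a constant $C_0\ge1$ with $\Omega_i\le C_0\mathcal B$ on $\{r\le3\}$. For fixed $\nu$ and all sufficiently small $t$, this inequality holds on the whole plane. Indeed, Lemma 3 provides the Gaussian bound outside a large disc and uniform convergence to $G$ inside it. The maximum principle on $\{r\ge3\}$ concludes the proof. ∎

Lemma 9 has two consequences:
$$\sup_{L\le r\le2L}g_i^{-1/2}|w_i|\quad\text{and}\quad\int_{r\ge L}r^n\big(\Omega_i+|w_i|\big)\quad\text{are negligible.} \tag{5.3}$$
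For the integral, use Lemma 9 up to $r=e^{L^2/(2n+4)}$, and the moment of order $n+1$ from (2.2) beyond that radius.

### 5.2. The equation in the cores

Subtracting the equation for $F_i$ from (2.5) gives
$$\ell^2\partial_tw_i+\{\Psi_i,w_i\}+g_i\partial_\theta\big(\phi_i-h_i[\beta]\big)=\nu\mathcal L_iw_i-R_i .$$
Set
$$f_i=\Gamma_i\,\zeta_1\,g_i^{-1/2}w_i .$$
This function is supported in $\{r\le2L\}$. By Lemma 9 it is bounded in $L^2\cap L^\infty$. By Lemmas 3 and 9, it tends to $0$ in $L^2$ as $t\to0$. It solves
$$\ell^2\partial_tf+JAf=J\Xi\beta+\nu(\mathcal Hf+\mathcal Ef+\mathcal R), \tag{5.4}$$
where $\mathcal H=G^{-1/2}\mathcal LG^{1/2}=\Delta-\frac{r^2}{16}+\frac12$ and
$$(\mathcal Ef)_i=\big(g_i^{-1/2}\mathcal L_ig_i^{1/2}-\mathcal H-\tfrac12\partial_\tau\log g_i\big)f_i-\nu^{-1}g_i^{-1/2}\operatorname{div}\big(g_i^{1/2}f_i\nabla^\perp\Psi_i'\big).$$

The remainder $\mathcal R$ consists of $-\nu^{-1}\Gamma_i\zeta_1g_i^{-1/2}R_i$ and three kinds of cutoff errors:

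- commutators with $\zeta_1$, which are supported in $\{L\le r\le2L\}$ and contain at most one derivative of $w$;
- the velocity induced by $(1-\zeta_1)w$, multiplied by a Gaussian factor;
- the nonlocal terms on $\{r\ge L\}$, which carry a factor $\sqrt{g_i}$ or $\sqrt{g_0}$.

All three are negligible in $H^{-1}$, by (5.3) and (2.3). Hence
$$\|\mathcal R\|_{H^{-1}}\lessapprox\varepsilon^2\nu^q. \tag{5.5}$$

### 5.3. Dissipation of the wave action

Write $\|f\|_{(\alpha)}=\|(1-\partial_\theta^2)^{\alpha/2}f\|_2$, and define
$$\|f\|_Q^2=\langle Q_0f,f\rangle,\qquad\|f\|_{\mathcal H}^2=\langle Q_0(1-\mathcal H)f,f\rangle .$$
The operators $\partial_1\pm\mathrm i\partial_2$ shift angular modes by one. Therefore
$$\|f\|_Q\simeq\|f\|_{(-1/2)},\qquad \|f\|_{\mathcal H}\simeq\|\nabla f\|_{(-1/2)}+\|(1+r)f\|_{(-1/2)}.$$
Each angular mode $f_m$ of our $f$ satisfies $|m|\,\|f_m\|_2\le2L\|\nabla f_m\|_2$, because of its support. So
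$$\|f\|_2\le CL\|f\|_{\mathcal H}. \tag{5.6}$$

The harmonic oscillator $\mathcal H$ has eigenvalues $0,-\frac12,-1,\dots$. Let $\pi$ be the projection on the first two eigenspaces. In each component, these are spanned by $\sqrt G$ and the $\xi_j\sqrt G$.

Since $z_i$ is the centroid of $\rho_i$, we have $\int\Omega_i=1$ and $\int\Phi_i\Omega_i=0$. By Lemma 6 and (5.3), the integrals of $f_i$ against $\sqrt{g_i}$ and $\sqrt{g_i}\,\Phi_i$ are $\lessapprox\varepsilon^2\nu^q$. By (3.6), it follows that
$$\|\pi f\|_{\mathcal H}\lessapprox\varepsilon\|f\|_Q+\varepsilon^2\nu^q. \tag{5.7}$$

Let $v=Wf$ and $Q=W^*Q_0W$. Then $Q=Q_0\Pi_0+Q_1$ with $Q_1\in\varepsilon\mathcal I$. Combining (3.5), (5.4), Proposition 8 and $|\beta|\le\nu$, we find
$$\ell^2\partial_tv=-Dv+\nu Zf+\nu W(\mathcal Hf+\mathcal Ef+\mathcal R),\qquad\|Z\|_{L^2\to L^2}\lessapprox\varepsilon .$$
Pair this equation with $Q_0v$ and divide by $\nu$. The only term of size $1/\nu$ is the one containing $D$, and it vanishes. We are left with
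$$\frac t2\frac d{dt}\|v\|_Q^2=\langle Q_0\Pi_0f,\mathcal Hf\rangle+\langle Q_1f,\mathcal Hf\rangle+\langle Q_0v,Zf\rangle+\langle Qf,\mathcal Ef+\mathcal R\rangle. \tag{5.8}$$

*The main term.* The operators $\mathcal H$, $Q_0$, $\Pi_0$ and $\pi$ commute, and $\Pi_0\mathcal H=(1-\pi)\mathcal H$. On the range of $1-\pi$ we have $-\mathcal H\ge\frac12(1-\mathcal H)$. So the first term in (5.8) is at most $-\frac12\|(1-\pi)f\|_{\mathcal H}^2$.

*The second and third terms.* The definition of $\mathcal I$ and the form of $Q_0$ give
$$\|Q_1f\|_{(1/2)}+\|\nabla Q_1f\|_{(1/2)}\lessapprox\varepsilon\|f\|_{\mathcal H},\qquad \|Qf\|_{(1/2)}+\|\nabla Qf\|_{(1/2)}\le C\|f\|_{\mathcal H}. \tag{5.9}$$
By (5.9), (5.6) and the support of $f$, both terms are $\lessapprox\varepsilon\|f\|^2_{\mathcal H}$.

*The last term.* On functions supported in $\{r\le 2L\}$, the first part of $\mathcal E$ has the form $\sum_{|\alpha|,|\alpha'|\le1}\partial^\alpha c_{\alpha\alpha'}\partial^{\alpha'}$. Its coefficients are smooth, supported in $\{r\le4L\}$, and have all derivatives $\lessapprox\varepsilon$. Multiplication by such a coefficient has norm $\lessapprox\varepsilon$ for $\|\cdot\|_{(\pm1)}$, and hence for $\|\cdot\|_{(-1/2)}$. By (5.9), this part contributes $\lessapprox\varepsilon\|f\|_{\mathcal H}^2$.

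For the second part of $\mathcal E$, integrate by parts and use (5.2) and (5.6). Its contribution is
$$\lessapprox\varepsilon^{1/8}\|Qf\|_{H^1}\|f\|_2\lessapprox\varepsilon^{1/8}\|f\|_{\mathcal H}^2 .$$
By (5.5), $|\langle Qf,\mathcal R\rangle|\lessapprox\varepsilon^2\nu^q\|f\|_{\mathcal H}$.

*Conclusion.* Using (5.7) and Young's inequality, we obtain
$$t\frac d{dt}\|v\|_Q^2+\frac12\|f\|_{\mathcal H}^2\lessapprox\varepsilon^4\nu^{2q}.$$
Since $v\to0$ as $t\to0$ and $\varepsilon$ is proportional to $t^\gamma$, integration gives $\|v\|_Q\lessapprox\varepsilon^2\nu^q$. Now $\|v-\Pi_0f\|_Q\lessapprox\varepsilon\|f\|_Q$, and (5.7) controls $(1-\Pi_0)f$. Hence
$$\|f\|_Q\lessapprox\varepsilon^2\nu^q.$$

By duality, $\|\zeta_1w\|_{H^{-1}}\le C\|f\|_Q$. By (2.2), $\|\zeta_1w\|_{H^1}\le CL/\nu$. Interpolation gives $\|\zeta_1w\|_2\lessapprox\varepsilon\nu^{(q-1)/2}$. Together with (5.3) and $q=2k+5$, this yields
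$$\int(1+r^2)|w|\le C\varepsilon^{1/2}\nu^{k+2}. \tag{5.10}$$
For small $\nu$ this strictly improves (5.1). Therefore $T'=T$, and (5.3) and (5.10) hold on $(0,T]$.

## 6. Proofs of the main results

### Proof of Theorem 1

*Parts (d) and (a).* Part (d) follows from (5.10) and the bound $|\beta|\le C(\|w\|_1+\nu^q)$.

By (3.4), along the true path $\chi_i$ and $F_i/G-1$ are $O(a^2)$ in $\mathcal P$. Hence $|\hat F_i-G|\le Ca^2e^{-r^2/5}$, and
$$\int(1+r^2)\,|\hat\Omega_i-G|\le C\eta,\qquad \eta:=a^2+\nu^k\varepsilon^{1/2}. \tag{6.1}$$
This proves (a).

*Part (b).* We have
$$\dot z_i=\sum_{j\ne i}\Gamma_j\iint K\big(z_{ij}+\ell(\xi-\xi')\big)\hat\Omega_i(\xi)\hat\Omega_j(\xi')\,d\xi\,d\xi'.$$
By (5.3) and (2.3), we may restrict the integral to $r,r'\le2L$ at negligible cost. There the kernel is harmonic in each variable. By the mean value property, $G\otimes G$ contributes $K(z_{ij})$ up to a negligible error.

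The difference $\hat\Omega_i\otimes\hat\Omega_j-G\otimes G$ has zero mass and zero first moments. By Taylor's formula and (6.1), it contributes $O(\ell^2d^{-3}\eta)$, again up to a negligible error. This proves (b).

*Part (c).* The conservation of $\sum\Gamma_iz_i$ follows from the oddness of $K$. The bound on $I$ follows from (6.1) and the identities
$$I(z^0)+4\nu t\sum_i\Gamma_i=\int|x|^2\omega=I(z)+\nu t\sum_i\Gamma_i\int r^2\hat\Omega_i,\qquad\int r^2G=4 .$$

For $H$, let $e(t)=\iint\log|x-x'|\,\omega(x)\omega(x')$. The energy identity reads $\dot e=4\pi\nu\|\omega\|_2^2$. By (2.2), (5.3) and (6.1),
$$e=H(z)+(\log\ell+c_G)\sum_i\Gamma_i^2+O(\eta),\qquad 4\pi\nu\|\omega\|_2^2=\frac1{2t}\sum_i\Gamma_i^2+O\Big(\frac\eta t\Big).$$
Here $c_G=\iint\log|\xi-\xi'|\,G(\xi)G(\xi')$, we used $\int G^2=1/8\pi$, and the interaction terms in $e$ were expanded as in (b).

Since $\frac{d}{dt}\log\ell=\frac1{2t}$, the leading terms cancel on integration. As $\eta\le\varepsilon^2+\nu\varepsilon^{1/2}$, we obtain
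$$|H(z)-H(z^0)|\le C(\varepsilon^2+\nu)\le C\nu^{(1-s)/2}. \qquad ∎$$

### Proof of Corollary 2

In cases 4 and 5 the symmetry is preserved, by uniqueness, so we consider only symmetric configurations. We claim that in each case there is $d_*>0$ with the following property: if $\sum\Gamma_iz_i$ has its initial value and $H,I$ are close enough to their initial values, then $d\ge d_*$.

1. $I$ bounds all distances above, and then $H$ bounds them below.

2. $H$ determines the distance.

3. The quantity
$$\Lambda=\sum_{i<j}\Gamma_i\Gamma_j|z_{ij}|^2=I\sum_i\Gamma_i-\Big|\sum_i\Gamma_iz_i\Big|^2$$
stays bounded and away from $0$. Suppose that $|z_{12}|\to0$ and $|z_{13}|\to l\in[0,\infty]$ along a sequence of such configurations. If $l=0$, then $\Lambda\to0$. If $0<l<\infty$, then $H$ is unbounded. If $l=\infty$, the boundedness of $\Lambda$ forces $\Gamma_1+\Gamma_2=0$, and then $H=2\Gamma_1\Gamma_2\log|z_{12}|+o(1)$ is unbounded. Each case is a contradiction.

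4. Let $b_1,b_2>0$ be the heights of the two positive vortices. Then $\Gamma_1b_1+\Gamma_2b_2$ is constant, and
$$-\tfrac12H=\sum_{i=1}^2\Gamma_i^2\log(2b_i)+\Gamma_1\Gamma_2\log\Big(1+\frac{4b_1b_2}{|z_{12}|^2}\Big).$$
If $z_{12}\to0$, both heights tend to a positive constant and $H$ is unbounded. So $|z_{12}|$ is bounded below. The last logarithm is then bounded, so $b_1$ and $b_2$ are bounded below as well.

5. $I$ determines the radius of the polygon.

Now apply Theorem 1 with $k=2$ and an exponent $s'\in(s,1)$. For small $\nu$, hypothesis (1.1) holds as long as $t\le\nu^{-s}$ and $d\ge d_*/2$. On that interval, (c) and the claim give $d\ge d_*$. By continuity, $d\ge d_*$ on all of $[0,\nu^{-s}]$. Hence $a^2\le C\nu t$, and (a) and (b) give the stated bounds. ∎
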